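\documentclass[a4paper,10pt]{scrartcl}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}\newcommand{\Z}{\mathbb Z}
\newcommand{\cA}{\mathcal A}\newcommand{\cL}{\mathcal L}\newcommand{\cS}{\mathcal S}\newcommand{\cV}{\mathcal V}
\newcommand{\eps}{\varepsilon}\newcommand{\hs}{\mathrm{hs}}
\DeclareMathOperator{\Tr}{Tr}\DeclareMathOperator{\val}{val}\DeclareMathOperator{\Ai}{Ai}
\renewcommand{\Im}{\operatorname{Im}}
\newtheorem{defi}{Definition}[section]
\newtheorem{thm}[defi]{Theorem}\newtheorem{lem}[defi]{Lemma}
\newtheorem{pro}[defi]{Proposition}\newtheorem{cor}[defi]{Corollary}
\title{The Edge Universality Classes of Mean-Field\\ Random Matrices with Arbitrary Symmetries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

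\begin{abstract}
We study centered self-adjoint $N\times N$ random matrices with $\E H^2=1+O(N^{-1})$ whose covariance operator has norm $O(N^{-1})$. The entries are either jointly Gaussian, with no further condition on their covariance, or dependent within arbitrary classes of bounded size, with vanishing third moments. We determine all possible limits of the largest eigenvalues. They are indexed by a finite-dimensional real algebra of approximate symmetries, a trace, and the generator of a quantum Markov semigroup on this algebra. Every such triple occurs, and the limit has explicit cumulants. It is the superposition of Airy processes predicted by Dyson's threefold way exactly when the generator vanishes. In particular, we obtain a necessary and sufficient condition for GOE edge statistics.
\end{abstract}

\section{Introduction}

In 1962, Dyson \cite{Dys} traced the random matrix models of Wigner \cite{Wig} back to a theorem of algebra. The symmetries of a family of Hamiltonians, antiunitary ones included, span a direct sum of matrix algebras over the reals, the complex numbers and the quaternions $\mathbb H$. Each summand suggests one of the three Gaussian ensembles GOE, GUE and GSE.

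According to the Wigner--Dyson--Gaudin--Mehta conjecture, nothing but this symmetry type should be visible in the local eigenvalue statistics. At the spectral edge, the three ensembles give the point processes $\mathrm{Airy}_\beta$ with $\beta=1,2,4$ \cite{TW}. For real and complex matrices with independent entries, edge universality was proved in \cite{Sos,FS,EYY,LY}.

Once the entries are dependent, the symmetry type is no longer part of the definition of the model. An example is the fourfold symmetry $h_{xy}=\bar h_{yx}=h_{-y,-x}$, which appears in an approximation of the Anderson model \cite{BMR}. Alt \cite{Alt} proved that it is compatible with the local semicircle law. The global law holds for far more general identifications of entries \cite{SS} and for far more general covariances \cite{BBvH}. This raises the question which local statistics such matrices can have. Dyson's list cannot be the whole answer, since a symmetry may hold only approximately.

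Edge universality for correlated matrices was established in \cite{AC,AEKS}. These works allow general densities of states. However, they assume decay of correlations and a lower bound on the covariance, which rules out linear constraints among the entries. Outside Dyson's list, particular transitions are understood. The GOE--GUE crossover at the edge was computed in \cite{FNH}, and its universality was shown in \cite{FS,EZ}. Weakly coupled Wigner blocks were analysed on both sides of the transition in \cite{FSYY}. For independent entries with a variance profile, Sodin \cite{Sod} and Liu and Zou \cite{LZ1,LZ2} related the edge statistics, including critical ones, to the Markov chain of the variances.

Our main result is a complete list of the edge limits of mean-field matrices in the normalization of the semicircle law. We assume no symmetry, no irreducibility and no lower bound on the covariance. For Gaussian entries we assume no decay of correlations either. The matrices that commute with $H$ up to an error of order $N^{-1/6}$ form an algebra in the limit. The limit of the largest eigenvalues depends only on this algebra, on its trace, and on the quadratic form that measures the error. We do not treat the bulk of the spectrum or band matrices, and for non-Gaussian entries we need the third moments to vanish.

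The starting point of the proof is the expansion of Chebyshev polynomials into ribbon graphs due to Feldheim and Sodin \cite{FS}, in the Gaussian form used in \cite{LZ1}; see also \cite{Oko}. For independent entries, the terms of this expansion are nonnegative and are controlled by transition probabilities. For a general covariance they are contractions of tensor networks and have no sign. The main new ingredients are two estimates on these networks, Lemmas \ref{lem:pieces} and \ref{lem:explore}, which use only the norm of the covariance. Together they make the expansion absolutely summable up to the degree $N^{1/3}$ needed at the edge.

The article is organized as follows. Section 2 contains the model and the results, and Section 3 applies them to the fourfold symmetry. Section 4 provides the tools for the proof, which occupies Section 5. The reduction to Gaussian entries is proved in Section 6.

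\section{Main Result}

We formulate everything for real symmetric matrices. A complex Hermitian $n\times n$ matrix is a real symmetric operator on $\C^n=\R^{2n}$ with doubled eigenvalues, and likewise for quaternions. In this way, unitary and antiunitary symmetries both become real matrices commuting with $H$.

We write $\|B\|$ for the operator norm and $\|B\|_\hs$ for the Hilbert--Schmidt norm. We set $\langle B\rangle=N^{-1}\Tr B$ and $\|B\|_2=\langle B^*B\rangle^{1/2}$. Linear maps on $M_N(\R)$ are measured in the operator norm induced by $\|\cdot\|_2$. The dimension $N$ tends to infinity through an arbitrary set of integers.

Let $H=(h_{xy})$ be a centered real symmetric $N\times N$ random matrix with eigenvalues $\lambda_1\ge\lambda_2\ge\dots$. For constants $K\geq1$ and $\mu_p$ we assume the following.
\begin{enumerate}[(A)]
\item $\|\E H^2-1\|\le K/N$.
\item $\E|\Tr BH|^2\le KN^{-1}\|B\|_\hs^2$ for all matrices $B$.
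\item Either the entries are jointly Gaussian, or the following holds. The positions $(x,y)$ are partitioned into classes of at most $K$ elements, each invariant under transposition. Different classes are independent, $\E|\sqrt Nh_{xy}|^p\le\mu_p$ for all $p$, and all joint third moments of the entries vanish.
\end{enumerate}

The \emph{self-energy operator} $\cS(B)=\E HBH$ is self-adjoint on $M_N(\R)$. We denote its eigenvalues by $\sigma_1\ge\sigma_2\ge\dots$. If $\E H^2=1$, then
\begin{equation}\label{eq:dirichlet}
\langle B^T(1-\cS)B\rangle=\tfrac12\,\E\|HB-BH\|_2^2 .
\end{equation}
Thus the eigenvectors with $\sigma_\alpha$ close to $1$ are the approximate symmetries of $H$.

\begin{defi}[Symmetry Datum]\label{def:datum}
A \emph{symmetry datum} $(\cA,\tau,\cL)$ consists of the following.
\begin{itemize}
\item A finite-dimensional real $*$-algebra $\cA=\bigoplus_iM_{k_i}(\F_i)$ with $\F_i\in\{\R,\C,\mathbb H\}$.
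\item A trace $\tau\colon\cA\to\R$ with $\tau(1)=1$ such that $\tau(a^*b)$ is a scalar product.
\item A self-adjoint map $\cL$ on $\cA$ that commutes with $*$ and satisfies $\cL1=0$, such that $e^{-x\cL}$ is completely positive on $\cA\otimes\C$ for all $x\ge0$.
\end{itemize}
We say that $H$ \emph{has this datum} if there are linear maps $J=J_N\colon\cA\to M_N(\R)$ with $J1=1$, $J(a^*)=(Ja)^T$ and $\sup_N\|Ja\|<\infty$ such that, for all $a,b,c\in\cA$,
\begin{equation}\label{eq:datum}
\langle Ja\,Jb\,Jc\rangle\to\tau(abc),\qquad
\bigl\|\bigl(1+N^{1/3}(1-\cS)\bigr)^{-1}-J(1+\cL)^{-1}J^*\bigr\|\to0 .
\end{equation}
\end{defi}

To describe the limits we need ribbon graphs. A \emph{ribbon} has four legs $1,2,3,4$. Its two \emph{sides} join $1$ to $2$ and $3$ to $4$. Its first \emph{end} joins $1$ to $3$, and its second end joins $2$ to $4$. A \emph{diagram} $D$ is a perfect matching of the legs of $v\geq1$ numbered ribbons. Together with the sides, the matching forms closed curves, the \emph{faces} $f_1,\dots,f_k$, whose numbering is part of $D$. Together with the ends it forms closed curves called \emph{nodes}. We call $D$ \emph{cubic} if every node consists of three ends. Let $\mathcal D_k$ be the set of connected cubic diagrams with $k$ faces. If the ribbons are given lengths, $|f_j|$ denotes the total length of the sides in $f_j$.

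For cubic $D$ we define a multilinear form $\cV_D$ of $v$ arguments in $\cA\otimes\cA$. If the $i$th argument is $a_i\otimes a_i'$, place $a_i$ and $a_i'$ on the two ends of ribbon $i$. Go around each node and apply $\tau$ to the product of the three elements, taking the adjoint when an end is passed from its higher to its lower leg. The value of $\cV_D$ is the product over all nodes.

Let $b_1,\dots,b_d$ be an orthonormal eigenbasis of $\cL$ with eigenvalues $\gamma_1\le\dots\le\gamma_d$, and set
\[
\theta(x)=\sum_\alpha e^{-x\gamma_\alpha}\,b_\alpha\otimes b_\alpha,\qquad \psi_s(x)=\frac{x}{\sqrt{\pi s}}\,e^{-x^2/(4s)} .
\]
For $s_1,\dots,s_k>0$ we define
\begin{equation}\label{eq:kappa}
\kappa_k(s_1,\dots,s_k)=\kappa_k^\circ+\sum_{D\in\mathcal D_k}\frac1{4^vv!}\int_{\R_+^v}\prod_{j=1}^k\psi_{s_j}(|f_j|)\;\cV_D\bigl(\theta(x_1),\dots,\theta(x_v)\bigr)\,dx .
\end{equation}
Here $x_i$ is the length of ribbon $i$, $\kappa_k^\circ=0$ for $k\ge3$, and
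\[
\kappa_1^\circ=\frac1{2\sqrt\pi s_1^{3/2}}+\int_0^\infty\psi_{s_1}(2x)\Tr\bigl(*\circ e^{-x\cL}\bigr)\frac{dx}{4x},\qquad
\kappa_2^\circ=\int_0^\infty\psi_{s_1}(x)\psi_{s_2}(x)\Tr e^{-x\cL}\,\frac{dx}{2x}.
\]

\begin{thm}[Classification]\label{thm:main}
For every symmetry datum the series \eqref{eq:kappa} converges absolutely. There is a unique point process $\Ai(\cA,\tau,\cL)$ with points $\xi_1\ge\xi_2\ge\dots$ for which $\kappa_k(s_1,\dots,s_k)$ is the joint cumulant of the variables $\sum_ie^{s_j\xi_i}$, $j=1,\dots,k$. Moreover:
\begin{enumerate}[(i)]
\item If $H$ satisfies (A)--(C) and has the datum $(\cA,\tau,\cL)$, then for every fixed $n$
\[
\bigl(N^{2/3}(\lambda_i-2)\bigr)_{i\le n}\to(\xi_i)_{i\le n}\quad\text{in distribution.}
\]
\item Every sequence of matrices satisfying (A)--(C) has a subsequence that has a datum.
\item Every datum belongs to a sequence of Gaussian matrices satisfying (A) and (B).
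\end{enumerate}
\end{thm}

The next theorem locates Dyson's classes in this list. By $\mathrm{Airy}_\beta$ we mean the limit of $n^{2/3}(\lambda_i-2)$ for the Gaussian ensemble of size $n$ whose spectrum fills $[-2,2]$. Let $\beta_i=\dim_\R\F_i$, and let $\tau_i$ be the trace of the unit of the $i$th summand of $\cA$.

\begin{thm}[Threefold Way]\label{thm:three}
\begin{enumerate}[(i)]
\item The process $\Ai(\cA,\tau,0)$ is the union of independent $\mathrm{Airy}_{\beta_i}$ processes. The $i$th one is dilated by $(k_i\beta_i/\tau_i)^{2/3}$, and each of its points has multiplicity $k_i\beta_i$.
\item The law of $\Ai(\cA,\tau,\cL)$ determines the eigenvalues of $\cL$ with their multiplicities. In particular, it is one of the processes in (i) if and only if $\cL=0$.
\end{enumerate}
\end{thm}

Thus there is a continuum of different universality classes. We do not claim that the law determines the whole datum.

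\begin{cor}\label{cor:tw}
Under (A)--(C), the rescaled largest eigenvalues converge to $\mathrm{Airy}_1$ if and only if $N^{1/3}(1-\sigma_2)\to\infty$. If $H$ is the real form of a complex Hermitian matrix, the rescaled largest eigenvalues of the latter converge to $\mathrm{Airy}_2$ if and only if $N^{1/3}(1-\sigma_3)\to\infty$.
\end{cor}

\section{Random Matrices with a Fourfold Symmetry}

In this section, $H=(h_{xy})_{x,y\in\Z/N\Z}$ is the Hermitian matrix of \cite{Alt}. Its entries are centered and independent up to $h_{xy}=\bar h_{yx}=h_{-y,-x}=\bar h_{-x,-y}$. The matrix $S=(s_{xy})=(\E|h_{xy}|^2)$ is stochastic, and $R=(r_{xy})=(\E h_{xy}^2)$ is indexed by those $x,y$ with $x\ne-x$ and $y\neq-y$. We assume $\E|\sqrt Nh_{xy}|^p\le\mu_p$ and that the third moments of $(\operatorname{Re}h_{xy},\Im h_{xy})$ vanish. In \cite{Alt}, $S$ and $R$ control the stability of the two self-consistent equations. They also decide the edge statistics.

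\begin{cor}
The rescaled largest eigenvalues of $H$ converge to $\mathrm{Airy}_1$ if and only if
\[
N^{1/3}\bigl(1-\lambda_2(S)\bigr)\to\infty\quad\text{and}\quad N^{1/3}\bigl(1-\lambda_1(R)\bigr)\to\infty .
\]
\end{cor}

\begin{proof}
The matrix $H$ preserves the real subspace $\{w\in\C^N: w_{-x}=\bar w_x\}$. Use its basis consisting of $(e_x+e_{-x})/\sqrt2$ and $\mathrm i(e_x-e_{-x})/\sqrt2$, together with $e_x$ for $x=-x$. In this basis $H$ is real symmetric and satisfies (B) and (C) with classes of size at most $8$.

We compute $\cS$ in the original basis. The expectation $\E h_{xa}h_{by}$ vanishes unless $(b,y)$ is one of $(a,x)$, $(-a,-x)$, $(x,a)$, $(-x,-a)$. The last two cases contribute an operator of norm $O(N^{-1})$. The first two contribute
\[
\delta_{xy}\sum_as_{xa}B_{aa}+\delta_{x,-y}\sum_a(\E h_{xa}^2)B_{a,-a},
\]
where terms with both $x=-x$ and $a=-a$ are counted once. Taking $B=1$ gives (A). At most two indices satisfy $x=-x$, so $\cS=S\oplus R\oplus0+O(N^{-1/2})$. Now apply Corollary \ref{cor:tw}.
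\end{proof}

For example, let $s_{xy}=N^{-1}$. If $r_{xy}=0$ for $x\neq y$, the limit is $\mathrm{Airy}_1$ although the entries are complex. If instead $r_{xy}=N^{-1}(1-\gamma N^{-1/3})$ for $x\ne y$, the flip $e_x\mapsto e_{-x}$ is an approximate symmetry. Then $\cA=\R\oplus\R$, and $\cL$ has the eigenvalues $0$ and $\gamma$. For $\gamma=0$ we obtain two independent dilated $\mathrm{Airy}_1$ processes, and different values of $\gamma\geq0$ give different limits.

\section{Tools}

We call $H$ \emph{normalized Gaussian} if it is Gaussian, satisfies (B), and $\E H^2=1$ holds exactly. Except in Section 4.4, we assume this throughout the present section. We write $H=\sum_ig_iA_i$ with independent standard Gaussians $g_i$ and real symmetric $A_i$. Then $\sum_iA_i^2=1$ and $\cS(B)=\sum_iA_iBA_i$. By (B), the covariance operator $\Sigma(B)=\sum_i\Tr(A_iB)A_i$ and the Gram matrix $(\Tr A_iA_j)_{ij}$ have norm at most $K/N$. Constants $C$ may depend on $K$, and $N$ is always large.

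\subsection{The Self-energy Operator}

The map $\cS$ contracts the operator norm, so $|\sigma_\alpha|\le1$. It commutes with transposition. Hence it has a $\|\cdot\|_2$-orthonormal eigenbasis $(u_\alpha)$ of symmetric or antisymmetric matrices with $u_1=1$.

\begin{lem}\label{lem:S}
We have $\sum_\alpha\sigma_\alpha^2\le K$ and $|\sigma_\alpha|\,\|u_\alpha\|\le\sqrt K$.
\end{lem}

\begin{proof}
First, $\Tr\cS^2=\sum_{i,j}(\Tr A_iA_j)^2\le KN^{-1}\sum_i\Tr A_i^2=K$. Next, let $w,w'$ be unit vectors. By Cauchy--Schwarz, $\cS(w'w^T)$ has trace norm at most $1$, and by (B) it has operator norm at most $K/N$. So its Hilbert--Schmidt norm is at most $\sqrt{K/N}$. Therefore $|w^T\cS(B)w'|=|\Tr B\cS(w'w^T)|\le\sqrt K\|B\|_2$. Take $B=u_\alpha$.
\end{proof}

For $\theta\in M_N(\R)\otimes M_N(\R)$, let $\|\theta\|_\wedge$ be the infimum of $\sum\|B\|\|B'\|$ over all representations $\theta=\sum B\otimes B'$. Lemma \ref{lem:S} gives
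\begin{equation}\label{eq:theta}
\|\theta_\ell\|_\wedge\le K^2\quad\text{for }\ell\ge4,\qquad\text{where }\theta_\ell=\sum_\alpha\sigma_\alpha^\ell\,u_\alpha\otimes u_\alpha .
\end{equation}

\subsection{Tensor Networks}

A \emph{network} is a multigraph with a tensor at each vertex, having one index in $\{1,\dots,N\}$ for each incident half-edge, or \emph{leg}. Its value is obtained by contracting along all edges. An edge may carry a matrix of norm at most one, which is inserted in the contraction.

If the legs of a tensor are split into two groups, it becomes an operator between two tensor powers of $\R^N$. We call the norm of this operator the \emph{norm for the splitting}. If one group is empty, it is the Hilbert--Schmidt norm. The following principle is well known; compare \cite{MS}.

\begin{lem}\label{lem:order}
Order the vertices of a network without loops. Split the legs of each vertex into those leading to earlier and those leading to later vertices. Then the absolute value of the network is at most the product of the norms for these splittings.
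\end{lem}

\begin{proof}
Contract the vertices in the given order. Each step applies the operator of one vertex, tensored with an identity, to the tensor built so far.
\end{proof}

We attach to a ribbon of length $\ell\geq1$ the tensor
\begin{equation}\label{eq:T}
T^\ell_{x_1x_2x_3x_4}=\sum_{i_1,\dots,i_\ell}(A_{i_1}\cdots A_{i_\ell})_{x_1x_2}(A_{i_1}\cdots A_{i_\ell})_{x_3x_4}
=\frac1N\sum_\alpha\sigma_\alpha^\ell(u_\alpha)_{x_1x_3}(u_\alpha)_{x_2x_4}.
\end{equation}

\begin{lem}\label{lem:norms}
The norm of $T^\ell$ is at most
\begin{itemize}
\item $\sqrt K$ if one group is empty;
\item $\sqrt{K/N}$ if one group consists of a single leg;
\item $1$ for $\{1,3\}|\{2,4\}$, and for $\{1,4\}|\{2,3\}$ if $\ell=1$;
\item $K/N$ for all other splittings into two pairs.
\end{itemize}
\end{lem}

\begin{proof}
For $\{1,3\}|\{2,4\}$ the operator is $\cS^\ell$. This gives the first and third bounds, since $T^1$ is symmetric in its last two legs. For a unit vector $w$,
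\[
\Bigl\|\sum_iA_iw\otimes A_i\Bigr\|^2=\sum_{i,j}(w^TA_iA_jw)\Tr A_iA_j\le K/N .
\]
This is the second bound for $\ell=1$. For larger $\ell$, apply $\cS^{\ell-1}$ to two of the three remaining legs.

The last bound for $\ell=1$ is $\|\Sigma\|\le K/N$. For $\ell\ge2$, each group contains one leg of each end. Write $T^\ell$ as a contraction of $T^1$ and $T^{\ell-1}$. Apply the first as a map from one leg to three, and then the second as a map from three legs to one.
\end{proof}

The last estimate is a relative of the bound on crossings in \cite{BBvH}.

\subsection{Chebyshev Polynomials}

Define $Q_n$ by $Q_n(2\cos\vartheta)=2\cos n\vartheta$. Take $k$ cycles consisting of $n_1,\dots,n_k\ge3$ \emph{letters}, and call the connections between consecutive letters \emph{links}. A \emph{pairing} $\pi$ partitions the letters into pairs, called \emph{chords}. Assign an index $i$ to each chord and put $A_i$ on both of its letters. Let $\val(\pi)$ be the product of the $k$ traces, summed over all indices. This is the value of a network whose vertices are the chords, each carrying $T^1$, and whose edges are the links. We call $\pi$ \emph{reduced} if no chord joins consecutive letters, that is, if the network has no loops.

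\begin{lem}\label{lem:wick}
The joint cumulant of $\Tr Q_{n_1}(H),\dots,\Tr Q_{n_k}(H)$ is the sum of $\val(\pi)$ over all connected reduced pairings.
\end{lem}

\begin{proof}
For $n\ge3$, $Q_n(x)=\sum_M(-1)^{|M|}x^{n-2|M|}$, where $M$ runs over the sets of disjoint links of an $n$-cycle. Since $\sum_iA_i^2=1$, a chord joining consecutive letters can be deleted without changing the value. By Wick's formula and inclusion--exclusion, $\E\prod_j\Tr Q_{n_j}(H)$ is therefore the sum over all reduced pairings. Values multiply over connected components, which gives the claim.
\end{proof}

Let $p_t$ be the law at time $t$ of the random walk on $\Z$ that jumps to each neighbour at rate one. Then
\begin{equation}\label{eq:heat}
e^{t(x-2)}=p_t(0)+\sum_{n\ge1}p_t(n)Q_n(x),\qquad \sum_{n\in\Z}p_t(n)e^{ny}=e^{2t(\cosh y-1)} .
\end{equation}
We use the standard bound $2np_t(n)\le Ce^{-n^2/(Ct)}$ for $0\leq n\le t$. We also use the local limit theorem: if $t=sN^{2/3}$ and $n/N^{1/3}\to x$, then $N^{1/3}p_t(n)\to(4\pi s)^{-1/2}e^{-x^2/(4s)}$, and so $2np_t(n)\to\psi_s(x)$.

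\subsection{Comparison with Normalized Gaussian Matrices}

Our basic observable is
\[
Z_H(s)=\Tr\exp\bigl(sN^{2/3}(H-2)\bigr),\qquad s>0 .
\]

\begin{thm}[Comparison]\label{thm:comp}
Let $H$ satisfy (A)--(C) and $\E H^2\le1$. There is a normalized Gaussian matrix $\tilde H$, with constant $2K$ in (B), whose self-energy operator is $\cS+O(N^{-1})$ and for which
\[
\E\phi\bigl(Z_H(s_1),\dots,Z_H(s_k)\bigr)-\E\phi\bigl(Z_{\tilde H}(s_1),\dots,Z_{\tilde H}(s_k)\bigr)\to0
\]
for all $s_1,\dots,s_k>0$ and all smooth compactly supported $\phi$.
\end{thm}

We prove this in Section 6, using only Proposition \ref{pro:limit} from the next section.

\section{Proof of the Main Result}

In Sections 5.1--5.3, $H$ is normalized Gaussian. We expand the cumulants of $Z_H$ into diagrams, estimate the diagrams, and pass to the limit. Section 5.4 deduces the results of Section 2.

\subsection{Diagram Expansion}

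Let $n_0=N^{1/3}\log^3N$ and $t=sN^{2/3}$. In view of \eqref{eq:heat}, we set
\begin{equation}\label{eq:Zhat}
\hat Z(s)=N\bigl(p_t(0)-p_t(2)\bigr)+\sum_{3\le n\le n_0}p_t(n)\Tr Q_n(H).
\end{equation}
By the recursion for Bessel functions, the first term equals $Np_t(1)/t$. It converges to $(2\sqrt\pi s^{3/2})^{-1}$.

Let $\pi$ be a connected reduced pairing. A \emph{step} is a pair of links that join two chords and together use all four of their letters. Two letters share at most one link, so different steps have no link in common. Hence each chord belongs to at most two steps. The steps therefore organize the chords into maximal paths and cycles, which we call open and closed \emph{ladders}.

A closed ladder is the whole of $\pi$, and there are two kinds.
\begin{itemize}
\item For $k=2$ and $n_1=n_2=n$ there are $2n$ closed ladders, each of value $\Tr\cS^n$.
\item For $k=1$ and $n_1=2\ell$ there is one, which pairs opposite letters. Its value is $\Tr(\mathsf t\circ\cS^\ell)$, where $\mathsf t$ is transposition.
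\end{itemize}

Otherwise $\pi$ consists of $v$ open ladders with $\ell_1,\dots,\ell_v$ chords. Each is a ribbon carrying the tensor $T^{\ell_i}$. The ladders can be numbered in $v!$ ways. The legs of a ladder can be numbered in $4$ ways if $\ell_i\ge2$, and in $8$ ways if $\ell_i=1$. The links outside the steps then define a connected diagram $D$ with $|f_j|=n_j$.

We call the pairs $(D,\ell)$ obtained in this way \emph{admissible} and write $\val(D,\ell)$ for their value. A pairing with its numbering is recovered from $(D,\ell)$ by choosing a first letter and a direction on each face. Let $t_j=s_jN^{2/3}$ and $w_j(n)=2np_{t_j}(n)\mathbf 1(n\le n_0)$. By Lemma \ref{lem:wick}, the joint cumulant of $\hat Z(s_1),\dots,\hat Z(s_k)$ is the sum of the constant in \eqref{eq:Zhat} (if $k=1$), the closed ladders, and
\begin{equation}\label{eq:exp}
\sum_{(D,\ell)\text{ admissible}}\frac{2^{-\#\{i:\ell_i=1\}}}{4^vv!}\prod_{j=1}^kw_j(|f_j|)\,\val(D,\ell).
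\end{equation}
Every $D\in\mathcal D_k$ is admissible with all lengths $\ell_i\ge4$.

\subsection{Auxiliary Estimates}

Call a ladder \emph{long} if $\ell_i\ge4$. Let $r$ be the number of long ladders. A \emph{triangle} is a node consisting of three ends of long ladders; let $T$ be their number. The \emph{defect}
\[
\delta=(v-r)+(2r-3T)
\]
vanishes exactly when all ladders are long and $D$ is cubic.

\begin{lem}\label{lem:pieces}
There is an absolute constant $c\in(0,1/2)$ such that $|\val(D,\ell)|\le C^vN^{-r/3-c\delta}$ for all admissible $(D,\ell)$.
\end{lem}

\begin{proof}
Expand the long ladders by \eqref{eq:T} and \eqref{eq:theta}. Each yields a factor $K^2/N$, and each of its two ends becomes a matrix of norm at most one, which we call a \emph{mark}. The remaining network splits into connected pieces. Consider a piece with $q$ chords and $h$ marks, and denote its absolute value by $P$.

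The pieces with $(q,h)=(0,3)$ are the triangles, and they satisfy $P\le N$. The numbers $h$ add up to $2r$, and the numbers $q$ add up to a value between $v-r$ and $3v$. It therefore suffices to show, for every other piece,
\begin{equation}\label{eq:piece}
P\le C^qN^{h/3-c(q+h)} .
\end{equation}

\emph{Step 1: $P\le C^qN$ always, and $P\le C^q$ if $h\le3$.}
If $q=0$, the piece is the trace of a product of marks, so $P\le N$. Here $h=1$ is impossible since $\pi$ is reduced, and $h=2$ is impossible since it would produce a further step. Hence $h\ge4$.

Let $q\ge1$. We view the piece as a network of chords with the marks on its edges, and we remove chords with a loop one at a time. Let $B$ be the matrix on the loop. If the loop joins the two letters of the chord, the chord becomes the matrix $\cS(B)$ on an edge. If the loop joins a letter to itself, the chord becomes $\Sigma(B)$, and $\|\Sigma(B)\|_\hs\le K/\sqrt N$. Both matrices have norm at most one.

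If the process stops at a nonempty network without loops, then $P\le K^{q/2}$ by Lemmas \ref{lem:order} and \ref{lem:norms}. Otherwise it ends with a single trace, and $P\le N$. If a loop of the second kind was removed, this is the trace of a matrix with Hilbert--Schmidt norm at most $K/\sqrt N$, because no later operation increases that norm. Then $P\le K$.

In the remaining case the piece is a single cycle with noncrossing chords, so at least two of its edges are loops. A loop without a mark is impossible since $\pi$ is reduced. A loop with exactly one mark would form a step with the end of a long ladder, contradicting its maximality. Hence $h\ge4$.

\emph{Step 2: $P\le C^qN^{h-q/280}$ for $q\geq1$.}
At most $2h$ chords are incident to an edge with a mark. The other chords are called \emph{unmarked}, and they have no loops. No chord is joined to another by four unmarked edges, as this would be a closed ladder. Call an unmarked chord \emph{plain} if it has two neighbours and is joined to each by a double edge that uses both of its letters.

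Adjacent plain chords form a step. So a connected cluster of plain chords lies in a ladder that is not long, and it has at most three elements. It is not the whole piece, since $\pi$ is not a closed ladder. Thus it is joined by a double edge to a chord that is not plain. Every chord has at most two double edges, so at least $q/7$ chords are not plain. At least $q/7-2h$ of them are unmarked.

Such a chord either has a neighbour joined to it by one or three edges, or has a double edge that uses a single one of its letters. Suppose that this neighbour precedes the chord and that all its other neighbours follow it. Then the chord has norm at most $\sqrt{K/N}$ by Lemma \ref{lem:norms}. In a uniformly random order this event has probability at least $1/20$. So in some order it occurs for at least $(q/7-2h)/20$ chords.

The other chords without loops have norm at most $\sqrt K$. After its loops are contracted, a chord with $j\geq1$ loops has norm at most $N^{j/2}$ for any splitting. There are at most $h$ loops, since each carries a mark. Lemma \ref{lem:order} gives $P\le C^qN^{h/2-(q/7-2h)/40}$, which completes Step 2.

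If $q\ge560h$, Step 2 gives $P\le C^qN^{-(q+h)/1120}$. Otherwise $q+h\le561h$, and Step 1 gives $P\le C^qN^{h/4}=C^qN^{h/3-h/12}$. This proves \eqref{eq:piece} with $c=1/7000$.
\end{proof}

This estimate will suffice for $v\le N^{c/2}$. For larger $v$ there are too many diagrams. We then choose the order of contraction by an exploration that at the same time encodes the diagram.

\begin{lem}\label{lem:explore}
To each diagram $D$ occurring in \eqref{eq:exp} one can assign $g(D)\in\{0,\frac12,1,\dots,2v\}$ with two properties.
\begin{enumerate}[(i)]
\item $|\val(D,\ell)|\le C^vN^{-g(D)}$ for all admissible $\ell$.
\item At most $k!\,v!\,C^vv^{5g/2}$ diagrams with $v$ ribbons and $k$ faces have $g(D)=g$.
\end{enumerate}
\end{lem}

\begin{proof}
Regard the ladders as the vertices of a $4$-regular network. A ladder with a loop has $\ell_i\ge2$, and the loop joins its two ends. It has only one loop because it is open. Split every such ladder into its first chord and the rest; the two parts are joined by a triple edge. We obtain a connected network without loops on $v'\le2v$ vertices.

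An edge of multiplicity exactly two joins two unsplit ladders and is not a step. By Lemma \ref{lem:norms}:
\begin{itemize}
\item[$(*)$] At one endpoint of such an edge, the splitting that separates its two legs from the other two has norm at most $K/N$.
\end{itemize}

\emph{The order.} We process the vertices one at a time, beginning with a vertex of ribbon $1$. The \emph{score} of an unprocessed vertex is its number of edges to processed ones. We always choose a vertex of score $4$ if there is one, otherwise of score $3$, otherwise of score $1$, and otherwise of score $2$. When a vertex is processed, we reveal its remaining edges in the order of its legs. Ties are broken by the order in which vertices were discovered.

Let $a_j$ be the number of vertices processed with score $j$, so $a_0=1$. Counting edges gives $\sum_jja_j=2v'$. Hence
\begin{equation}\label{eq:g1}
g_1:=\tfrac12(a_1+a_3)=a_3+a_4-1 .
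\end{equation}
Call a vertex \emph{sudden} if it reaches score $4$ from a score at most $2$, and let $b$ be the number of sudden vertices. Any other vertex reaches score $4$ from score $3$. By our rule this happens while a vertex of score $3$ is processed, and such a vertex has only one edge to reveal. Therefore $a_4\le a_3+b$, and \eqref{eq:g1} gives
\begin{equation}\label{eq:a4}
2a_4\le g_1+1+b .
\end{equation}

Let $b'\le b$ count the sudden vertices that reach score $4$ while a vertex of score $2$ is processed. The two vertices are then consecutive in our order and are joined by exactly two edges. By $(*)$, their contraction has Hilbert--Schmidt norm at most $K^{3/2}/N$. We merge these $b'$ disjoint pairs and apply Lemmas \ref{lem:order} and \ref{lem:norms}. This proves (i) with $g(D)=g_1+b'$.

\emph{The encoding.} Call a revealed edge \emph{cheap} in the following two cases:
\begin{enumerate}[(a)]
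\item it has the same target as an earlier edge revealed from the same vertex;
\item it is not of type (a), and just before the current vertex was processed, its target was one of at most four unprocessed vertices of odd score.
\end{enumerate}
The target of a cheap edge has already been discovered, and it can be specified in a bounded number of ways. The same number of choices suffices for the $v'-1$ edges that discover a new vertex. Let $y$ be the number of all other edges. For given $y$, the network with its numbered legs is determined up to isomorphism by one of $C^vv^y$ codes.

We claim that there are at least $a_2+b-b'$ cheap edges. The sum of the scores of the unprocessed vertices counts the edges of a cut in a $4$-regular graph. So the number of vertices of odd score is always even. It is zero when a vertex of score $2$ is chosen. If the two edges of that vertex have the same target, the second is of type (a).

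Otherwise two vertices of odd score are created. Consider the first later vertex after whose processing none is left. It has score $1$ or $3$, so it changes at most three other scores. Just before it was processed there were thus two or four vertices of odd score, and it has an edge of type (b).

This produces $a_2$ different cheap edges. Each of the $b-b'$ sudden vertices not counted by $b'$ is the target of a further edge of type (a). The claim follows.

Since $v'=1+2g_1+a_2+a_4$, the claim and \eqref{eq:a4} yield
\[
y\le v'+1-(a_2+b-b')=2+2g_1+a_4-b+b'\le\tfrac52(g_1+1)+\tfrac12b'\le\tfrac52\bigl(g(D)+1\bigr).
\]
Recording which vertices came from a split, and numbering the ribbons and faces, costs at most $C^vv!\,k!$. This proves (ii).
\end{proof}

\subsection{Convergence of the Laplace Transforms}

\begin{pro}\label{pro:limit}
Let $H$ be normalized Gaussian. Then $Z_H(s)-\hat Z(s)\to0$ in probability, and all joint cumulants of the $\hat Z(s_j)$ are bounded in $N$. If $H$ has a datum, these cumulants converge to \eqref{eq:kappa}, and the series converges absolutely. Moreover, with $C$ independent of $k$,
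\begin{equation}\label{eq:growth}
|\kappa_k(s_1,\dots,s_k)|\le k!\,C^k+\mathbf 1(k=1)\,s_1^{-3/2}\qquad\text{if }s_1+\dots+s_k\le1 .
\end{equation}
\end{pro}

\begin{proof}
Let $s=\sum_js_j$ and $t=sN^{2/3}$. We first bound the sum of the absolute values of the terms in \eqref{eq:exp}.

\emph{Diagrams with $v\le N^{c/2}$.} Fix $v,r,T$ and the set of long ribbons. The triangles can be chosen in at most $(8(2v)^3)^T/T!$ ways. The remaining legs can be matched in at most $(4v)^{2v-3T}$ ways. We use $1/j!\le e^vv^{-j}$ here and below. The number of diagrams divided by $v!$ is thus at most
\[
k!\,C^vv^{v-T}\le k!\,C^vv^{r/3+\delta}.
\]
Since $\sum_j|f_j|=2\sum_i\ell_i$, Cauchy--Schwarz gives $\prod_jw_j(|f_j|)\le C^k\exp(-(\sum_i\ell_i)^2/(Ct))$. The sum of this over all lengths is at most
\[
C^k3^v(Ct)^{r/2}\,\Gamma(r/2+1)/r!\le C^{k+v}(t/v)^{r/2}.
\]
By Lemma \ref{lem:pieces}, the terms with given $v,r,T$ contribute at most
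\begin{equation}\label{eq:small}
k!\,C^{k+v}s^{r/2}v^{\delta-r/6}N^{-c\delta}\le k!\,C^{k+v}s^{r/2}v^{-v/6}N^{-c\delta/3},
\end{equation}
where we used $v-r\le\delta$. This is summable over $v,r,T$, and the terms with $\delta\ge1$ contribute $o(1)$.

\emph{Diagrams with $v>N^{c/2}$.} Here constants may depend on $k$. The cutoff in $w_j$ forces $\sum_i\ell_i\le kn_0$. So there are at most $C^v(n_0/v)^r$ length vectors with $r$ long ladders, and $v^{5/2}/N\le v^{-1/3}$.

Fix $v$, $r$ and $g=g(D)$. Write $\max\{g,\,r/3+c(v-r)\}=r/3+y$, so that $y\ge c(v-r)$. By Lemmas \ref{lem:pieces} and \ref{lem:explore}, these terms contribute at most
\[
C^v\Bigl(\frac{n_0}v\Bigr)^r\Bigl(\frac{v^{5/2}}N\Bigr)^{r/3+y}\le(C\log^3N)^v\,v^{-r/6-y/3}\le\bigl(Cv^{-c/3}\log^3N\bigr)^v .
\]
The sum over $v>N^{c/2}$, $r$ and $g$ tends to zero.

Closed ladders have value at most $K$ by Lemma \ref{lem:S}, and their total weight is bounded. Hence the cumulants are bounded.

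\emph{Removal of the truncation.} Take $k=1$, $s=1$, and let $n$ be an even integer closest to $N^{1/3}$. Our bounds give $p_t(n)|\E\Tr Q_n(H)|\le C$, so $|\E\Tr Q_n(H)|\le CN^{1/3}$. We have $Q_n\ge-2$ on $\R$ and $Q_n(\pm2\cosh\vartheta)\ge e^{n\vartheta}$. With $\vartheta=N^{-1/3}\log^2N$, Markov's inequality gives
\[
\mathbb P\bigl(\|H\|>2\cosh\vartheta\bigr)\le3Ne^{-n\vartheta}\to0 .
\]
Now let $s$ be arbitrary. If $\|H\|\le2\cosh\vartheta$, the second formula in \eqref{eq:heat} with $y=2\vartheta$ yields
\[
\sum_{n>n_0}p_t(n)|\Tr Q_n(H)|\le2N\exp\bigl(-n_0\vartheta+8t\vartheta^2\bigr)=2N\exp\bigl(-\log^5N+8s\log^4N\bigr)\to0 .
\]
Finally, $\Tr Q_1(H)$ and $\Tr Q_2(H)+N$ are centered with variance at most $2K$, and their coefficients tend to zero. Thus $Z_H(s)-\hat Z(s)\to0$ in probability.

\emph{The limit.} Suppose that $H$ has a datum with $d=\dim\cA$. Let $\Pi$ be the projection onto the span of $u_1,\dots,u_d$. By \eqref{eq:datum} we have $J^*J\to1$, and
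\[
N^{1/3}(1-\sigma_\alpha)\to\gamma_\alpha\quad(\alpha\le d),\qquad N^{1/3}(1-\sigma_{d+1})\to\infty,\qquad\|\Pi Ja-Ja\|_2\to0 .
\]
By Lemma \ref{lem:S} we may replace $J$ by $\Pi J$. Split $\theta_\ell=\theta_\ell'+\theta_\ell''$ into the terms with $\alpha\le d$ and $\alpha>d$. Functional calculus in \eqref{eq:datum} shows that
\[
\theta'_\ell=(J\otimes J)\bigl(\theta(\ell/N^{1/3})+o(1)\bigr)
\]
uniformly for bounded $\ell/N^{1/3}$. For any interval $I$ of integers $\ell\ge4$, summing the geometric series gives
\begin{equation}\label{eq:hard}
\Bigl\|\sum_{\ell\in I}\theta''_\ell\Bigr\|_\wedge\le\sum_{\alpha>d}\frac{2\sigma_\alpha^4\|u_\alpha\|^2}{1-\sigma_\alpha}\le\frac{2K^2}{1-\sigma_{d+1}}=o(N^{1/3}).
\end{equation}

By \eqref{eq:small} it remains to treat a fixed $D\in\mathcal D_k$ with all $\ell_i\ge4$. It has $2v/3$ nodes, so \eqref{eq:T} gives
\[
\val(D,\ell)=N^{-v/3}\,\cV_D^N(\theta_{\ell_1},\dots,\theta_{\ell_v}).
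\]
Here $\cV^N_D$ is defined like $\cV_D$ with $\langle\cdot\rangle$ in place of $\tau$, and it is bounded by $\prod_i\|\theta_{\ell_i}\|_\wedge$. As a function of $x=\ell/N^{1/3}$, the weight $\prod_jw_j(|f_j|)$ has a Gaussian bound and converges locally uniformly to $\prod_j\psi_{s_j}(|f_j|)$.

Approximate this limit by a function that is constant on each of finitely many boxes and zero elsewhere. The error is controlled by \eqref{eq:theta}. On each box, \eqref{eq:hard} shows that all terms containing some $\theta''$ vanish in the limit. The remaining term is a Riemann sum for the integral in \eqref{eq:kappa}.

The closed ladders contribute
\[
\sum_{3\le n\le n_0}2np_{t_1}(n)p_{t_2}(n)\Tr\cS^n\qquad\text{and}\qquad\sum_{2\le\ell\le n_0/2}p_{t_1}(2\ell)\Tr(\mathsf t\circ\cS^\ell).
\]
The same argument, with $\sum_\alpha\sigma_\alpha^2\le K$ in place of \eqref{eq:theta}, shows that they converge to the integrals in $\kappa_2^\circ$ and $\kappa_1^\circ$. These integrals are at most $d\leq K$ in absolute value. Absolute convergence and \eqref{eq:growth} now follow from \eqref{eq:small} with $\delta=0$.
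\end{proof}

\subsection{Proof of the Main Result}

Multiplying $H$ by $1+O(N^{-1})$ does not affect the limit of the rescaled largest eigenvalues. Changing $\cS$ by $O(N^{-1})$ does not affect \eqref{eq:datum}. After enlarging $K$, we may therefore assume $\E H^2\le1$ and use Theorem \ref{thm:comp}.

\begin{proof}[Proof of Theorem \ref{thm:main} (iii)]
Let $\cA$ act by left multiplication on $\bigoplus_i\F_i^{k_i\times n_i}=\R^N$, where $k_i\beta_in_i=\tau_iN+O(1)$. Let $J$ be this embedding, which we suppress in the notation. Then $\langle a\rangle=\tau(za)$ for a positive central element $z=1+O(N^{-1})$. With $c_\alpha=\exp(-\gamma_\alpha N^{-1/3})$, define
\[
\Psi(B)=\sum_\alpha c_\alpha b_\alpha\langle b_\alpha^TB\rangle .
\]
This is the composition of the conditional expectation onto $\cA$, multiplication by $z$, and $\exp(-N^{-1/3}\cL)$. So it is completely positive, and its Choi matrix is real and positive semidefinite. In other words, there is a centered real Gaussian matrix $X$ with
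\begin{equation}\label{eq:model}
\E X_{xy}X_{x'y'}=\frac1N\sum_\alpha c_\alpha(b_\alpha)_{xx'}(b_\alpha)_{yy'} .
\end{equation}
The matrix $H=(X+X^T)/\sqrt2$ satisfies (B), and
\[
\cS(B)=\Psi(B)+N^{-1}\sum_\alpha c_\alpha b_\alpha B^Tb_\alpha .
\]
Since $\Psi(1)=1+O(N^{-1})$, (A) holds. Since $\cS=J\exp(-N^{-1/3}\cL)J^*+O(N^{-1})$ and $J^*J=1+O(N^{-1})$, \eqref{eq:datum} holds.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} (ii)]
By Theorem \ref{thm:comp} we may assume that $H$ is normalized Gaussian. By Lemma \ref{lem:S}, there are a subsequence and $d\le K$ such that $N^{1/3}(1-\sigma_\alpha)$ has a finite limit $\gamma_\alpha$ for $\alpha\le d$ and diverges for $\alpha=d+1$. The matrices $u_1,\dots,u_d$ are bounded in norm. Passing to a further subsequence, each of them is either always symmetric or always antisymmetric, and all traces $\langle u_\alpha u_{\alpha'}u_{\alpha''}\rangle$ converge.

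Let $\cA$ be the Euclidean space with orthonormal basis $b_1,\dots,b_d$. Set
\[
Jb_\alpha=u_\alpha,\qquad\cL b_\alpha=\gamma_\alpha b_\alpha,\qquad\tau(a)=\langle Ja\rangle,\qquad J(a^*)=(Ja)^T,\qquad ab=\lim J^*(Ja\,Jb).
\]
By the Leibniz rule for commutators, the form \eqref{eq:dirichlet} is $O(N^{-1/3})$ at $B=Ja\,Jb$. Hence the squared distance of $Ja\,Jb$ from the range of $J$ is at most $CN^{-1/3}/(1-\sigma_{d+1})$, which tends to zero. Thus
\[
\|Ja\,Jb-J(ab)\|_2\to0 .
\]
All these matrices are bounded in norm, so the identities of matrix algebra pass to the limit. The space $\cA$ is an associative unital $*$-algebra, $\tau$ is a trace, $\tau(a^*b)$ is the given scalar product, and \eqref{eq:datum} holds. Left multiplication is a faithful $*$-representation of $\cA$ on a Euclidean space. By the theorems of Wedderburn and Frobenius, $\cA$ has the form required in Definition \ref{def:datum}.

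Finally, $e^{-x\cL}$ is completely positive if and only if $\sum_{i,j}\tau\bigl(c_i^*e^{-x\cL}(a_i^*a_j)c_j\bigr)\ge0$ for all finite families $a_i,c_i$ in $\cA\otimes\C$. This expression is the limit of the corresponding one for the completely positive map $\cS^\ell$, evaluated at $Ja_i$ and $Jc_i$, with $\ell=\lfloor xN^{1/3}\rfloor$.
\end{proof}

\begin{proof}[Proof of the rest of Theorem \ref{thm:main}]
Let $H$ have the given datum; by (iii), such an $H$ exists. Then $\tilde H$ has the same datum, and Proposition \ref{pro:limit} applies to it. By Theorem \ref{thm:comp}, each $Z_H(s)$ is tight. Therefore the point processes $\xi^N=\sum_i\delta_{N^{2/3}(\lambda_i-2)}$ are tight in the vague topology. Let $\xi$ be a limit along a subsequence, and set $Z(s)=\int e^{sx}\xi(dx)$. Since
\begin{equation}\label{eq:tails}
\int_{|x|>L}e^{sx}\xi^N(dx)\le e^{-sL/2}\bigl(Z_H(s/2)+Z_H(2s)\bigr),
\end{equation}
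the vectors $(Z_H(s_j))_j$ converge in distribution to $(Z(s_j))_j$. So do the vectors $(\hat Z(s_j))_j$ formed from $\tilde H$. All moments of the latter are bounded, so the cumulants of $Z$ are given by \eqref{eq:kappa}.

These cumulants determine the law of $\xi$. Indeed, they give the Laplace transform of each moment measure $\E\xi^{\otimes k}$ on $(0,\infty)^k$, and hence the measure itself. Writing moments in terms of cumulants, \eqref{eq:growth} gives $\E Z(1/k)^k\le(Ck^{3/2})^k$. For continuous $f\ge0$ supported in $[-L,L]$ it follows that
\[
\E\,\xi(f)^k\le e^L\bigl(C\|f\|_\infty k^{3/2}\bigr)^k .
\]
By Carleman's criterion on the half-line, a law on $[0,\infty)$ with moments $m_k$ is determined by them if $\sum_km_k^{-1/(2k)}=\infty$. So the law of each $\xi(f)$ is determined, and with it the law of $\xi$. This proves existence, uniqueness and vague convergence.

As $s\to0$, the mean of $Z(s)$ diverges while its variance stays bounded. Hence $\xi$ has infinitely many points almost surely. By \eqref{eq:tails}, no points escape to $+\infty$. The convergence of the $n$ largest points follows.
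\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:three}]
(i) For $\cL=0$, the covariance operator of $X$ in \eqref{eq:model} is $B\mapsto N^{-1}\sum_\alpha b_\alpha Bb_\alpha^T$. It does not depend on the choice of the orthonormal basis, so its range commutes with all orthogonal elements of $\cA$. Thus the range lies in the commutant $\bigoplus_iM_{n_i}(\F_i)$. On each summand of the commutant the operator acts as a scalar.

Hence $H$ is a direct sum of independent Gaussian ensembles over $\F_i$ of sizes $n_i$, with every eigenvalue repeated $k_i\beta_i$ times. By (A), they are correctly normalized up to factors $1+O(N^{-1})$. Since $N/n_i\to k_i\beta_i/\tau_i$, the claim follows from Theorem \ref{thm:main} (i).

(ii) By \eqref{eq:kappa}, $\kappa_2(s_1,s_2)=\int\psi_{s_1}(y_1)\psi_{s_2}(y_2)\,\nu(dy)$ for a signed measure $\nu$ on $(0,\infty)^2$, and the integral converges absolutely. Up to explicit factors this is a Laplace transform in $(y_1^2,y_2^2)$. So $\kappa_2$ determines $\nu$. The term $\kappa_2^\circ$ contributes the measure $(2x)^{-1}\Tr e^{-x\cL}\,dx$ on the diagonal.

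A diagram $D\in\mathcal D_2$ contributes the image of an absolutely continuous measure under the linear map $x\mapsto(|f_1|,|f_2|)$. Each column of this map is $(2,0)$, $(1,1)$ or $(0,2)$. Since $D$ is connected, $(1,1)$ occurs. If it were the only column, the two faces would alternate around a node, which is impossible for three ends. So the map has rank two, and the contribution of $D$ is absolutely continuous.

The restriction of $\nu$ to the diagonal therefore determines $\Tr e^{-x\cL}$ for all $x>0$, and hence the eigenvalues of $\cL$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:tw}]
By Theorem \ref{thm:main} (ii) we may assume that $H$ has a datum. The first condition then says that $\dim\cA=1$. By Theorem \ref{thm:three}, this is equivalent to the limit being $\Ai(\R,\tau,0)=\mathrm{Airy}_1$. In the complex case, multiplication by $\mathrm i$ commutes with $H$, so the kernel of $\cL$ contains a copy of $\C$. The second condition says that $\dim\cA=2$, that is, $\cA=\C$ and $\cL=0$. We conclude in the same way.
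\end{proof}

\section{Proof of the Comparison Theorem}

We use a Green function comparison in the spirit of \cite{EYY}, with the Bernoulli interpolation of \cite{KY}. A local law is needed only for Gaussian matrices and only at two points. Set
\[
\eps=1/200,\qquad\eta=N^{-2/3+\eps},\qquad z=2+\mathrm i\eta,\qquad E=2+\eta,\qquad G(w)=(H-w)^{-1}.
\]

\begin{lem}\label{lem:local}
Let $H$ be Gaussian with (A) and (B), and suppose that $Z_H(1)$ is tight. In any deterministic orthonormal basis, with probability tending to one,
\[
\lambda_1\le2+\eta/2,\qquad\max_{w\in\{z,E\}}\max_{x,y}|G_{xy}(w)+\delta_{xy}|\le C\sqrt\eta .
\]
\end{lem}

\begin{proof}
The first claim follows from tightness. For the second we use the method of characteristics \cite{vSW}. Let $m$ be the Stieltjes transform of the semicircle law at $z$. Then $m=-1/(z+m)$, $|m+1|\le C\sqrt\eta$, and $\rho=\Im m$ is comparable to $\sqrt\eta$.

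In $H=\sum_ig_iA_i$, replace the $g_i$ by independent Brownian motions to obtain $H_u$ for $0\le u\le1$. Let $z_u=z+(1-u)m$, $\eta_u=\Im z_u$ and $G=G_u=(H_u-z_u)^{-1}$. Then $G_0=m$, and It\^o's formula gives
\begin{equation}\label{eq:flow}
dG=-G\,dH_u\,G+G\bigl(\cS(G)-m\bigr)G\,du .
\end{equation}
Let $\Theta_u=\|\cS(G_u)-m\|$ and $\Lambda_u=\max_{x,y}|(G_u)_{xy}-m\delta_{xy}|$, so that $\Theta_0\le K/N$ and $\Lambda_0=0$. We stop the process when $\Theta_u$ reaches $N^\eps/(N\eta_u)$ or $\Lambda_u$ reaches $\rho$. Until then $\Theta_u\le CN^{-\eps/2}\rho$. Since $GG^*=\Im G/\eta_u$, Cauchy--Schwarz gives, for every $B$,
\[
\|\cS(GBG)\|\le\|B\|\,\|\cS(GG^*)\|\le\|B\|\,(1+CN^{-\eps/2})\rho/\eta_u .
\]

The martingale part of $\cS(G)$ has the symmetric coefficients $M_i=-\cS(GA_iG)$. For a unit vector $w$, let $B_y=\cS(e_yw^*)$. Then
\[
\sum_yB_y^*B_y=\sum_{i,j}\Tr(A_iA_j)\,A_iww^*A_j\le KN^{-1}\cS(ww^*).
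\]
Together with (B), this yields
\[
\sum_i\|w^*M_i\|^2=\sum_{i,y}|\Tr A_iGB_yG|^2\le\frac K{N\eta_u^2}\sum_y\|B_yG\|_\hs^2\le\frac{K^2}{N^2\eta_u^2}\,w^*\cS(GG^*)w\le\frac{2K^2\rho}{N^2\eta_u^3}.
\]
We use the following concentration inequality \cite{BGM}. Suppose that the coefficients of a Brownian $N\times N$ matrix martingale started at zero satisfy $\|\sum_iM_iM_i^*\|,\|\sum_iM_i^*M_i\|\le q(u)$ with deterministic $q$. Then its norm exceeds $a$ before time $u$ with probability at most $CN\exp\bigl(-a^2/(C\int_0^uq)\bigr)$.

Since $d\eta_u=-\rho\,du$, here $\int_0^uq\le K^2(N\eta_u)^{-2}$. Apply the inequality on dyadic scales of $\eta_u$. With probability tending to one, up to the stopping time,
\[
\Theta_u\le\frac{N^{\eps/2}}{N\eta_u}+(1+CN^{-\eps/2})\int_0^u\frac{\rho}{\eta_{u'}}\Theta_{u'}\,du' .
\]
Gronwall's inequality gives $\Theta_u\le CN^{\eps/2}\log N/(N\eta_u)$.

For the entries, we use $\|Ge_x\|^2=\Im G_{xx}/\eta_u\le2\rho/\eta_u$. The martingale part of $G_{xy}$ in \eqref{eq:flow} has quadratic variation at most $4K\rho/(N\eta)\le CN^{-3\eps/2}\rho^2$. The integrated drift is at most $2N^\eps/(N\eta)\le CN^{-\eps/2}\rho$. So with probability tending to one the process is never stopped. This proves the claim at $z$.

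If $\lambda_1\le2+\eta/2$, then $|\lambda_i-z|\le C|\lambda_i-E|$ for all $i$. The resolvent identity gives
\[
|G_{xy}(E)-G_{xy}(z)|\le C\eta\,\|G(z)e_x\|\,\|G(z)e_y\|\le C\rho,
\]
which proves the claim at $E$.
\end{proof}

Fix an orthonormal basis. For $w\in\{z,E\}$ and a set $I$ of indices, let
\[
g_{xy}(w)=N^{1/5}\bigl(G_{xy}(w)+\delta_{xy}\bigr),\qquad\Phi=\sum_{w,x,y}|g_{xy}(w)|^{400},\qquad\omega_I=\sum_w\sum_{x\in I\text{ or }y\in I}|g_{xy}(w)|^{396}.
\]
Let $\chi\colon[0,\infty)\to[0,1]$ be smooth, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Let $\phi$ be smooth and compactly supported, or identically $1$. We define
\[
F(H)=\mathbf 1(\lambda_1<E)\,\chi(\Phi)\,\phi\bigl(Z_H(s_1),\dots,Z_H(s_k)\bigr).
\]
This function is smooth, because $\Phi$ diverges when an eigenvalue approaches $E$. Under the hypotheses of Lemma \ref{lem:local}, its first two factors equal $1$ with probability tending to one.

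\begin{lem}\label{lem:deriv}
Let $V$ be real symmetric, with entries bounded by $1$ and supported in $I\times I$, where $|I|\le K$. For $1\le r\le4$,
\[
|\partial_V^rF|\le CN^{1/10}\bigl(N^{-1/5}+N^{r/5}\omega_I\bigr)\mathbf 1(\Phi\le2).
\]
\end{lem}

\begin{proof}
We work on the support of $F$. There $|g_{xy}|\le2$, and H\"older's inequality gives $\sum_{w,x,y}|g_{xy}|^{396}\le CN^{1/50}$. Since $\partial_V^rG=(-1)^rr!(GV)^rG$, we have $|\partial_V^rg_{xy}|\le CN^{-1/5}$ if $x,y\notin I$, and $|\partial_V^rg_{xy}|\le CN^{1/5}$ in any case. Hence
\[
|\partial_V^r\Phi|\le C\bigl(N^{1/50-1/5}+N^{r/5}\omega_I\bigr),\qquad\omega_I\le CN^{1/50}.
\]

If $\phi$ has compact support, then also $\lambda_1\le2+CN^{-2/3}$. Let $t=s_jN^{2/3}$. For all $\lambda\le2+CN^{-2/3}$,
\[
\int_0^te^{u(\lambda-2)}du\le\frac{CN^\eps}{E-\lambda},\qquad te^{u(\lambda-2)}\le\frac{CN^\eps\eta}{|\lambda-z|^2}\quad(t/4\le u\le t).
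\]
For $U(u)=e^{u(H-2)}$ it follows that
\[
\int_0^tU_{xx}(u)\,du\le CN^\eps|G_{xx}(E)|\le CN^\eps,\qquad tU_{xx}(u)\le CN^\eps\Im G_{xx}(z)\le CN^{\eps-1/5},
\]
the latter for $t/4\le u\le t$. Moreover $|U_{xy}|\le U_{xx}+U_{yy}$. By Duhamel's formula,
\[
\partial_V^rZ_H(s_j)=(r-1)!\,t\int_{u_1+\dots+u_r=t}\Tr\bigl(VU(u_1)\cdots VU(u_r)\bigr).
\]
Use the second bound for the largest $u_i$ and the first bound for the others. This gives $|\partial_V^rZ_H(s_j)|\le CN^{r\eps-1/5}$. The claim follows from the chain rule, since $4/50+4\eps=1/10$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:comp}]
We first prove a replacement estimate. Let $a\in\{1,2\}$. Consider $H_*+\sum_jX_j$ and $H_*+\sum_jX_j'$, with all summands independent and real symmetric, under the following assumptions.
\begin{itemize}
\item $X_j$ and $X_j'$ are supported in $I_j\times I_j$, where $|I_j|\le K$.
\item There are at most $N^a$ values of $j$, and each index belongs to at most $N^{a-1}$ of the sets $I_j$.
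\item The entries of $\sqrt NX_j$ and $\sqrt NX_j'$ have bounded moments of every order, and their joint moments agree up to order $2a-1$.
\end{itemize}
We claim that the expectations of $F$ at the two matrices differ by $o(1)$.

Form $H^\vartheta$ by choosing $X_j$ with probability $\vartheta$ and $X_j'$ otherwise, independently for each $j$. Let $H^\vartheta_j$ be $H^\vartheta$ without the $j$th summand. Then
\[
\frac d{d\vartheta}\E F(H^\vartheta)=\sum_j\E\bigl[F(H_j^\vartheta+X_j)-F(H_j^\vartheta+X_j')\bigr].
\]
Expand around $H_j^\vartheta$ to order $2a-1$. The polynomial terms cancel. The derivatives of $F$ are polynomially bounded, so in the remainders we may assume that all entries of all $X_j$ and $X_j'$ are at most $N^{-1/2+\eps}$.

The $j$th remainder then involves derivatives of order $2a$ at points $H^\vartheta+V$. Here $V$ is supported in $I_j\times I_j$ and has entries at most $2N^{-1/2+\eps}$. If $\Phi\le2$ at such a point, the resolvent expansion shows that each $g_{xy}$ differs from its value at $H^\vartheta$ by at most $CN^{-3/10+\eps}$. In that case
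\[
\Phi(H^\vartheta)\le C,\qquad\omega_{I_j}(H^\vartheta+V)\le C\omega_{I_j}(H^\vartheta)+N^{-10}.
\]
Furthermore, $\Phi(H^\vartheta)\le C$ implies $\sum_j\omega_{I_j}(H^\vartheta)\le CN^{a-1+1/50}$. By Lemma \ref{lem:deriv}, the remainders add up to at most
\[
CN^{-a+4\eps}N^{1/10}\bigl(N^{a-1/5}+N^{2a/5}N^{a-1+1/50}\bigr)\le CN^{-1/20}.
\]
This proves the claim.

Suppose now that the first matrix satisfies the hypotheses of Lemma \ref{lem:local}. The claim with $\phi=1$ shows that $\E[\mathbf 1(\lambda_1<E)\chi(\Phi)]\to1$ for the second matrix as well. So we may drop these two factors from $F$, and the expectations of $\phi$ for the two matrices differ by $o(1)$. In particular, $Z(1)$ is tight for the second matrix too.

Let $H'$ be the Gaussian matrix with the same covariance as $H$. Then $\Delta=1-\E H^2$ satisfies $0\le\Delta\le K/N$. In an eigenbasis of $\Delta$, let $Y$ be diagonal with independent centered Gaussian entries of variances $\Delta_{xx}$, independent of $H'$. Set $\tilde H=H'+Y$. This matrix is normalized Gaussian with constant $2K$, and its self-energy operator is $\cS+O(N^{-1})$. By Proposition \ref{pro:limit}, $Z_{\tilde H}(1)$ is tight.

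The replacement estimate with $a=1$, in the eigenbasis of $\Delta$, removes the entries of $Y$ and compares $\tilde H$ with $H'$. If $H$ is Gaussian, we are done. Otherwise we apply it once more, with $a=2$ and in the original basis. We take $H_*=0$ and let $X_j$ and $X_j'$ be the restrictions of $H'$ and $H$ to the $j$th class in (C). Their moments agree up to order three, so this compares $H'$ with $H$.
\end{proof}

\end{document}
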